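\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Stein's multiplier theorem at $p=1$]{Stein's multiplier theorem at the endpoint $p=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Multipliers of Laplace transform type are bounded on $L^p$, $1<p<\infty$, for every symmetric diffusion semigroup. We settle the endpoint $p=1$, with no assumption on the underlying space. The weak type $(1,1)$ inequality holds, with an absolute constant, when the function being transformed satisfies a square Dini condition, and no weaker modulus of continuity suffices. In particular it holds for the imaginary powers of every generator. We also find the sharp weak type bound for the maximal function along sparse sets of times. In both proofs the pointwise convexity inequality replaces the Calder\'on--Zygmund decomposition.
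\end{abstract}
\maketitle

\section{Introduction}

The purpose of this note is to extract weak type estimates from the pointwise inequality
\begin{equation}\label{point}
A(\phi(f))(x)\leq\phi'(f(x))\,Af(x),
\end{equation}
where $\phi$ is convex. It was proved in \cite{CC} for fractional powers of the Euclidean Laplacian. C\'ordoba and Mart\'inez \cite{CM} carried it over to compact manifolds by observing that it is the derivative at $t=0$ of Jensen's inequality
\begin{equation}\label{jensen}
\phi(T_tf)\leq T_t(\phi(f)),
\end{equation}
which asks of $T_t=e^{-tA}$ only a positive kernel of unit mass. We shall apply both inequalities to truncations. The gap between their two sides then becomes a non-negative source of controlled mass, from which one can build a decomposition that involves no geometry. It gives the case $p=1$ of two theorems in Stein's monograph \cite{S}, which we now recall.

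\subsection{Spectral multipliers}

A function is of Laplace transform type if it has the form
\begin{equation}\label{laplace}
m(\xi)=\xi\int_0^\infty\psi(t)e^{-t\xi}\,dt,\qquad \psi\in L^\infty(0,\infty).
\end{equation}
The basic example is $m(\xi)=\xi^{i\gamma}$, for which $\psi(t)=t^{-i\gamma}/\Gamma(1-i\gamma)$. Stein proved that $m(A)$ is bounded on $L^p$, $1<p<\infty$, whenever $A$ generates a symmetric diffusion semigroup. Cowling \cite{Co} developed the theory for semigroups which need not be positive, and Carbonaro and Dragi\v{c}evi\'c \cite{CD} found the optimal sector of holomorphy for each $p$.

These arguments stop short of $p=1$. Stein's proof, for instance, ends with a conditional expectation, which is not bounded on $L^{1,\infty}$. The weak type $(1,1)$ inequality has therefore been established one setting at a time: for doubling spaces with heat kernel bounds \cite{DR,SW}, for manifolds of bounded geometry \cite{Tay}, for the Ornstein--Uhlenbeck operator \cite{GMST}. The constants depend on the dimension or on the geometry. For a general semigroup there are endpoint results in terms of BMO \cite{JM}, but we know of no weak type estimate, even for $A^{i\gamma}$.

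The closest work in spirit is the dimension-free weak type bound for the Euclidean Riesz transforms of Ouyang, Spector and Stockdale \cite{OSS}. They replace the Calder\'on--Zygmund cubes by the positivity set of a stationary obstacle problem. Here the exceptional set will come from an evolution problem, which also records the time at which each piece of mass is released. This is what leads to the optimal condition on $\psi$.

\subsection{Maximal functions}

The function $\sup_t|T_tf|$ is bounded on $L^p$ for $p>1$ \cite{S}, and the time averages of $T_t$ satisfy a weak type $(1,1)$ maximal inequality by the theorem of Hopf, Dunford and Schwartz. Without averaging the endpoint is false: Ornstein \cite{O} constructed a self-adjoint Markov operator whose powers fail to converge almost everywhere on an integrable function (see also \cite{Tao}). One may still ask how many times can be kept in the supremum. We shall see that lacunary sequences are always admissible, and that $N$ times per dyadic interval cost a factor $\log N$.

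\section{Statement of results}

Let $(X,\mu)$ be a $\sigma$-finite measure space and $A$ a non-negative self-adjoint operator on $L^2(\mu)$. We call $T_t=e^{-tA}$ a \emph{symmetric contraction semigroup} if it is contractive for the norms of $L^1$ and $L^\infty$. It is \emph{Markov} if moreover it preserves positivity and constants. This class includes the heat semigroup of any Riemannian manifold or weighted graph, Dirichlet-to-Neumann semigroups, magnetic Schr\"odinger semigroups with non-negative potential, and the Ornstein--Uhlenbeck semigroup in infinitely many variables.

We write $\|F\|_{1,\infty}=\sup_{\alpha>0}\alpha\,\mu\{|F|>\alpha\}$, and we put $m(0)=0$ in \eqref{laplace}. The letters $c,C$ denote positive absolute constants. The regularity of $\psi$ is measured by
\[
\omega_\psi(\delta)=\sup_{0<t\leq t'\leq(1+\delta)t}|\psi(t')-\psi(t)|,\qquad
[\psi]=\|\psi\|_\infty+\Big(\int_0^1\omega_\psi(\delta)^2\,\frac{d\delta}{\delta}\Big)^{1/2}.
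\]

\begin{theorem}\label{one}
For every symmetric contraction semigroup, every $m$ of the form \eqref{laplace} with $[\psi]<\infty$ and every $f\in L^1\cap L^2$,
\[
\|m(A)f\|_{1,\infty}\leq C\,[\psi]\,\|f\|_1 .
\]
\end{theorem}

\begin{corollary}\label{cor}
For every symmetric contraction semigroup and every $\gamma\in\mathbb{R}$,
\[
\|A^{i\gamma}f\|_{1,\infty}\leq C\,\frac{\sqrt{\log(2+|\gamma|)}}{|\Gamma(1-i\gamma)|}\,\|f\|_1 .
\]
If $m$ is bounded and holomorphic in a sector $|\arg z|<\theta$ with $\theta>\pi/2$, then $\|m(A)f\|_{1,\infty}\leq C_\theta\sup|m|\,\|f\|_1$.
\end{corollary}

Our second result concerns the maximal function.

\begin{theorem}\label{two}
Suppose that $\mathcal{T}\subset(0,\infty)$ has at most $N$ points in each interval $(t/2,t]$. Then, for every symmetric contraction semigroup and every $f\in L^1$,
\[
\Big\|\sup_{t\in\mathcal{T}}|T_tf|\Big\|_{1,\infty}\leq C\log(eN)\,\|f\|_1 .
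\]
\end{theorem}

Since almost everywhere convergence is known on $L^2$ \cite{S,Co}, it follows that $T_{2^j}f$ converges almost everywhere as $j\to\pm\infty$ for every $f\in L^1$. Both theorems are optimal.

\begin{theorem}\label{three}
\leavevmode
\begin{enumerate}
\item[(a)] Let $\omega$ be concave and non-decreasing on $[0,\infty)$, with $\omega(0)=0$ and $\int_0^1\omega(\delta)^2\,d\delta/\delta=\infty$. There are a bounded $\psi$ with $\omega_\psi\leq\omega$ and a symmetric Markov semigroup on a countable probability space such that $m(A)$ is not of weak type $(1,1)$.
\item[(b)] For every $k\geq1$ there are a symmetric Markov semigroup, a set $\mathcal{T}$ of $2^k$ times and an $f$ with $\|f\|_1=1$ such that $\|\max_{t\in\mathcal{T}}|T_tf|\|_{1,\infty}\geq k/17$.
\item[(c)] If $\psi$ is bounded and continuous, the supremum over all symmetric Markov semigroups of the weak type norm of $m(A)$ is at least $\|\psi\|_\infty$.
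\end{enumerate}
\end{theorem}

By (a), Stein's theorem fails at $p=1$ for general bounded $\psi$. By (c), the bound for $A^{i\gamma}$ is sharp up to the factor $\sqrt{\log(2+|\gamma|)}$. As $|\Gamma(1-i\gamma)|^{-2}=\sinh(\pi\gamma)/(\pi\gamma)$, no angle smaller than $\pi/2$ is admissible in Corollary \ref{cor}.

\section{Proof of theorem \ref{one}}

By a \emph{chain} we mean a finite set $X$, a measure $\mu>0$ and an operator
\[
Af(x)=\sum_ya(x,y)\big(f(x)-f(y)\big),\qquad \mu(x)a(x,y)=\mu(y)a(y,x)\geq0 .
\]
For a chain, \eqref{jensen} holds, and so does \eqref{point} with any subgradient in place of $\phi'$. We first dispose of the general case.

\begin{lemma}\label{reduction}
It suffices to prove Theorems \ref{one} and \ref{two} for chains and for $f\geq0$, with $\psi$ compactly supported in $(0,\infty)$ and $\mathcal{T}$ finite.
\end{lemma}

\begin{proof}
Multiply $\psi$ by $\chi_n(\log t)$, where the functions $0\leq\chi_n\leq1$ are $1$-Lipschitz, compactly supported and increase to $1$. This at most doubles $[\psi]$, and the multipliers converge pointwise and boundedly. In Theorem \ref{two} we may take $\mathcal{T}$ finite and $f\in L^1\cap L^2$. Each inequality then involves finitely many functions $F(A)f$, with $F$ bounded and continuous on $[0,\infty)$, and is preserved when these converge in $L^2$.

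By the spectral theorem we may therefore replace $A$ by $(I-T_\epsilon)/\epsilon$. Let $E$ be the averaging operator associated with finitely many disjoint sets of finite positive measures $\mu_a$. Such operators tend strongly to the identity as the family is enlarged and refined, so we may replace $T_\epsilon$ by $S=ET_\epsilon E$ and $f$ by $Ef$. On the range of $E$, the operator $S$ is a matrix with
\[
\mu_aS_{ab}=\mu_b\overline{S_{ba}},\qquad \sigma_a:=\sum_b|S_{ab}|\leq1 .
\]
An arbitrarily small change of phases, preserving these relations, gives $S_{ab}=|S_{ab}|\zeta_{ab}$, where $\zeta_{ab}=\overline{\zeta_{ba}}$ belongs to the group $G$ of $q$-th roots of unity for some even $q$. Give each pair $(a,z)$, $z\in G$, the mass $\mu_a/q$, and set
\[
\widetilde{S}h(a,z)=\sum_b|S_{ab}|\,h(b,z\zeta_{ab})+\frac{1-\sigma_a}{q}\sum_{z'\in G}h(a,z').
\]
Then $(I-\widetilde S)/\epsilon$ defines a chain. The map $Jf(a,z)=zf(a)$ satisfies $\widetilde SJ=JS$ and $|Jf|=|f|$, so the inequalities for this chain imply those for $(I-S)/\epsilon$. Finally, a complex function is a combination of four non-negative ones.
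\end{proof}

Fix a chain. Our inequalities do not change when $\mu$ is multiplied by a constant, so let $\mu$ be a probability. We need two classical $L^p$ estimates \cite{R,S}. Let $Y_t$ be the Markov process started from $\mu$. By reversibility $T_tg(Y_t)$ is a reversed martingale, and $T_{2t}g(Y_0)=\mathbb{E}[T_tg(Y_t)\,|\,Y_0]$. Hence Doob's inequality gives
\begin{equation}\label{max}
\|Mg\|_p\leq\frac{p}{p-1}\|g\|_p,\qquad Mg=\sup_{t\geq0}|T_tg|.
\end{equation}
The spectral theorem gives $\|m(A)g\|_2\leq\|\psi\|_\infty\|g\|_2$ and
\begin{equation}\label{square}
\|\mathcal{G}g\|_2\leq\frac12\|g\|_2,\qquad \mathcal{G}g=\Big(\int_0^\infty\tau|AT_\tau g|^2\,d\tau\Big)^{1/2}.
\end{equation}

The next lemma is our substitute for the Calder\'on--Zygmund decomposition.

\begin{lemma}\label{decomposition}
Let $f\geq0$ and $\lambda>0$. There are functions $s_0(x)\geq0$ and $s(x,t)\geq0$, and a set $\Omega\subset X$, with the following properties.
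\begin{enumerate}
\item[(i)] The function $\rho=s_0+\int_0^\infty s(\cdot,t)\,dt$ satisfies $\rho\leq\lambda$ and $\|\rho\|_1\leq\|f\|_1$.
\item[(ii)] $\mu(\Omega)\leq\|f\|_1/\lambda$.
\item[(iii)] If $v$ solves $\partial_tv+Av=s$, $v(\cdot,0)=s_0$, then $T_tf(x)=v(x,t)$ for all $x\notin\Omega$ and all $t\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the nonlinear problem
\[
\left\{\begin{array}{l}
\partial_th(x,t)+A(h_+)(x,t)=0\\
h(x,0)=f(x)-\lambda.
\end{array}\right.
\]
This is a globally Lipschitz system of ordinary differential equations, so it has a $C^1$ solution for all $t\geq0$. At a point where $h\leq0$, inequality \eqref{point} for $\phi(r)=r_+$ gives $A(h_+)\leq0$, that is, $\partial_th\geq0$. Consequently the locally Lipschitz function $h_-=h_+-h$ is non-increasing in $t$. Put
\[
s_0=\min(f,\lambda),\qquad s=-\partial_th_-\geq0 .
\]
Then
\[
\partial_th_++Ah_+=-s,\qquad h_+(\cdot,0)=f-s_0,
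\]
and therefore $T_tf=v+h_+$.

Since $h_-(\cdot,0)=\lambda-s_0$, we have $\rho=\lambda-\lim_{t\to\infty}h_-\leq\lambda$. Since the range of $A$ consists of functions of mean zero,
\[
0\leq\int h_+(\cdot,t)\,d\mu=\|f\|_1-\int\Big(s_0+\int_0^ts\,dr\Big)d\mu .
\]
This proves (i), and (ii) follows for $\Omega=\{\rho=\lambda\}$. If $x\notin\Omega$, then $h_-(x,t)$ decreases to a positive limit. Thus $h_+(x,t)=0$ for all $t$, which is (iii).
\end{proof}

Mass released at time $r$ is acted upon by the shifted multiplier
\[
m_r(\xi)=\xi\int_0^\infty\psi(r+\tau)e^{-\tau\xi}\,d\tau .
\]
Indeed, by Duhamel's formula $v(t)=T_ts_0+\int_0^tT_{t-r}s(r)\,dr$. Outside $\Omega$ we have $AT_tf=-\partial_tv=Av-s$. Multiplying by $\psi(t)$ and integrating, we find that, outside $\Omega$,
\begin{equation}\label{Z}
m(A)f=Z:=m(A)s_0+\int_0^\infty\big(m_r(A)-\psi(r)\big)s(r)\,dr .
\end{equation}
We shall estimate $Z$ in $L^2(X)$ by duality, which leads to a maximal function.

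\begin{lemma}\label{shifted}
For every $g$ and every $r>0$ we have, pointwise,
\[
\big|\big(m_r(A)-\psi(r)\big)g\big|\leq Hg:=M(m(A)g)+\|\psi\|_\infty Mg+\sqrt5\,[\psi]\,\mathcal{G}g .
\]
Moreover $\|Hg\|_2\leq6[\psi]\|g\|_2$.
\end{lemma}

\begin{proof}
From the identities
\[
T_rm(A)g=\int_r^\infty\psi(\tau-r)AT_\tau g\,d\tau,\qquad g-T_rg=\int_0^rAT_\tau g\,d\tau
\]
we obtain
\[
\big(m_r(A)-\psi(r)\big)g=T_rm(A)g-\psi(r)T_rg+\int_0^\infty k_r(\tau)AT_\tau g\,d\tau,
\]
where
\[
k_r(\tau)=\left\{\begin{array}{ll}
\psi(r+\tau)-\psi(r)&\text{if }\tau<r\\
\psi(\tau+r)-\psi(\tau-r)&\text{if }\tau>r.
\end{array}\right.
\]
The modulus of $k_r(\tau)$ is at most $\omega_\psi(\tau/r)$ for $\tau<r$, at most $2\|\psi\|_\infty$ for $r<\tau<3r$, and at most $\omega_\psi(3r/\tau)$ for $\tau>3r$. Hence
\[
\int_0^\infty|k_r(\tau)|^2\frac{d\tau}{\tau}\leq2\int_0^1\omega_\psi(\delta)^2\frac{d\delta}{\delta}+4\log3\,\|\psi\|_\infty^2\leq5[\psi]^2 .
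\]
The Cauchy--Schwarz inequality gives the pointwise bound. The $L^2$ bound follows from \eqref{max} and \eqref{square}.
\end{proof}

The operators in \eqref{Z} are symmetric for the bilinear pairing $\int fg\,d\mu$, and $|m(A)g|\leq Hg$. Because $s_0$ and $s$ are non-negative,
\[
\Big|\int Zg\,d\mu\Big|\leq\int\Big(s_0+\int_0^\infty s\,dr\Big)Hg\,d\mu\leq6[\psi]\,\|\rho\|_2\|g\|_2 .
\]
By (i), it follows that $\|Z\|_2^2\leq36[\psi]^2\lambda\|f\|_1$. Together with (ii) and Chebyshev's inequality, this yields
\[
\mu\{|m(A)f|>\alpha\}\leq\Big(\frac1\lambda+\frac{36[\psi]^2\lambda}{\alpha^2}\Big)\|f\|_1 .
\]
The choice $\lambda=\alpha/(6[\psi])$ proves Theorem \ref{one}. \qed

\medskip

Corollary \ref{cor} is now a computation. For $\psi(t)=t^{-i\gamma}$ we have $\omega_\psi(\delta)\leq\min(2,|\gamma|\delta)$, so $[\psi]\leq C\sqrt{\log(2+|\gamma|)}$. If $m$ is bounded and holomorphic in the sector, fix $\pi/2<\theta'<\min(\theta,\pi)$. Laplace inversion gives \eqref{laplace} with
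\[
\psi(t)=\frac{1}{2\pi i}\int e^{tz}m(z)\,\frac{dz}{z},
\]
the integral being taken upwards along the boundary of $\{|\arg z|<\theta',\ |z|>1/t\}$. Hence $|\psi(t)|+t|\psi'(t)|\leq C_\theta\sup|m|$, and this bounds $[\psi]$.

\section{Proof of theorem \ref{two}}

Here we use \eqref{jensen} directly. By Lemma \ref{reduction} we consider a chain, a function $f\geq0$ and times $t_1<\dots<t_K$. Given $\lambda>0$, we compare the truncation of the solution with the evolution of its previous truncation:
\[
v_k=\min(T_{t_k}f,\lambda),\qquad s_1=v_1,\qquad s_k=v_k-T_{t_k-t_{k-1}}v_{k-1}\quad(k\geq2).
\]
The function $\min(r,\lambda)$ is concave, so \eqref{jensen} gives $0\leq s_k\leq\lambda$. Moreover
\[
v_k=\sum_{i\leq k}T_{t_k-t_i}s_i,\qquad \sum_k\|s_k\|_1=\|v_K\|_1\leq\|f\|_1 .
\]
We split the first sum according to whether $t_i\leq t_k/2$ or not.

Let $j$ be the last index with $t_j\leq t_k/2$, if there is one. The terms with $i\leq j$ add up to
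\[
T_{t_k-t_j}v_j\leq T_{t_k/2}\min(T_{t_k/2}f,\lambda),
\]
again by \eqref{jensen}. Let $f^*=\sup_tT_tf(Y_t)$, and define $B$ on $X$ by $B(Y_0)=\mathbb{E}[\min(f^*,\lambda)\,|\,Y_0]$. The right-hand side above is at most $B$. Doob's weak type inequality $\mathbb{P}(f^*>\alpha)\leq\|f\|_1/\alpha$ gives
\[
\|B\|_2^2\leq\int_0^\lambda2\alpha\,\mathbb{P}(f^*>\alpha)\,d\alpha\leq2\lambda\|f\|_1 .
\]

There are at most $N$ remaining terms. For $1<p\leq2$, H\"older's inequality bounds their sum by
\[
B'=N^{1-1/p}\Big(\sum_i(Ms_i)^p\Big)^{1/p},
\]
and \eqref{max} gives
\[
\|B'\|_p^p\leq N^{p-1}\Big(\frac{p}{p-1}\Big)^p\lambda^{p-1}\|f\|_1 .
\]
For $p=1+1/\log(eN)$ the right-hand side is at most $C\log(eN)\lambda^{p-1}\|f\|_1$.

Neither $B$ nor $B'$ depends on $k$. Wherever $T_{t_k}f>\lambda$ for some $k$, we have $\lambda=v_k\leq B+B'$. By Chebyshev's inequality this set has measure at most $C\log(eN)\|f\|_1/\lambda$. \qed

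\section{Proof of theorem \ref{three}}

The examples reverse the decomposition of Section 3. We prescribe the times at which mass is released, and store it until then in a set of very small measure.

\begin{lemma}\label{delay}
Let $(X_0,\mu_0,A_0)$ be an irreducible chain with $\mu_0(X_0)=1$ and semigroup $P_t$, and choose $\tau_y>0$ for each $y\in X_0$. Fix a bounded continuous $\psi$ and finitely many times $t\notin\{\tau_y\}$. There are chains on sets $X\supset X_0$, with $\mu=\mu_0$ on $X_0$, and functions $f\geq0$ with $\|f\|_1=1$, such that the restrictions of $T_tf$ and $m(A)f$ to $X_0$ are arbitrarily close to
\[
u(t)=\sum_{y:\,\tau_y<t}P_{t-\tau_y}\one_y\qquad\text{and}\qquad W=\sum_y\big(m_{\tau_y}(A_0)-\psi(\tau_y)\big)\one_y
\]
respectively.
\end{lemma}

\begin{proof}
Attach to each $y$ a path $y^{(n)},\dots,y^{(1)},y^{(0)}=y$. Along the path, jumps towards $y$ have rate $n/\tau_y$ and jumps away from $y$ have rate $\epsilon n/\tau_y$. This is a chain for the measure $\mu(y^{(j)})=\epsilon^j\mu_0(y)$. Let $f=\epsilon^{-n}$ at the points $y^{(n)}$ and $f=0$ elsewhere. Then $\|f\|_1=1$, and by reversibility
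\[
\mu(x)T_tf(x)=\sum_y\mu_0(y)\,\mathbb{P}\big(Y_t=x\,|\,Y_0=y^{(n)}\big).
\]

As $\epsilon\to0$ the rates converge to those of a process whose only closed class is $X_0$. The time derivatives of the transition probabilities therefore converge, and they decay exponentially in $t$, uniformly for small $\epsilon$. So we may pass to the limit both in $T_tf$ and in $m(A)f=-\int\psi\,\partial_tT_tf\,dt$. On $X_0$ we obtain the expected values of the expressions $u(t)$ and $W$, with $\tau_y$ replaced by the arrival time at $y$. That time is a sum of $n$ independent exponential variables of mean $\tau_y/n$, and it tends to $\tau_y$ in probability as $n\to\infty$.
\end{proof}

If $X_0$ is a single point $y$, then $W=-\psi(\tau_y)$. This proves (c).

For (a) and (b) let $R=10^4$, and let $X_0=\{0,1\}^k$ with the uniform probability. Write $E_i$ for the conditional expectation given $x_1,\dots,x_i$, and $D_i=E_i-E_{i-1}$. With $\xi_0=0$ and $\xi_i=R^{i+1/2}$ for $i\geq1$, the operator
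\[
A_0=\sum_{i=1}^k\xi_iD_i=\sum_{i=1}^k(\xi_i-\xi_{i-1})(I-E_{i-1})
\]
defines an irreducible chain. Writing $x_{<i}=(x_1,\dots,x_{i-1})$, we have
\begin{equation}\label{haar}
D_i\one_y(x)=\left\{\begin{array}{ll}
2^{i-1-k}(-1)^{x_i+y_i}&\text{if }x_{<i}=y_{<i}\\
0&\text{otherwise.}
\end{array}\right.
\end{equation}
To each binary word $z$ of length $i\leq k$ we assign the time $\tau_z=1+\sum_{j\leq i}z_jR^{-j}$. In particular this defines $\tau_y$ for $y\in X_0$.

We begin with (b). Let $\mathcal{T}$ consist of the times $t_x=\tau_x+R^{-k}/4$, $x\in X_0$. Suppose that $x_i=1$, and let $y$ be one of the $2^{k-i}$ points with $y_{<i}=x_{<i}$ and $y_i=0$. Then $t=t_x-\tau_y$ lies in $[R^{-i}/2,2R^{-i}]$, and by \eqref{haar}
\begin{align*}
P_t\one_y(x)&=2^{-k}+\sum_{j<i}2^{j-1-k}e^{-\xi_jt}-2^{i-1-k}e^{-\xi_it}\\
&\geq2^{i-1-k}\big(e^{-\xi_{i-1}t}-e^{-\xi_it}\big)\geq2^{i-2-k}.
\end{align*}
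Hence $u(t_x)(x)\geq\frac14\sum_ix_i$, which is at least $k/8$ on a set of measure at least $1/2$. Lemma \ref{delay} gives (b).

For (a) put $a_i=\omega(R^{-i})$, so that $\sum a_i^2=\infty$. Let $\beta$ be the continuous function that equals $1$ on $[3/R,1/3]$, vanishes outside $[2/R,1/2]$ and is linear on the two remaining intervals. Define
\[
\psi_k(t)=\sum_{i=1}^k\ \sum_{z\in\{0,1\}^i}(-1)^{z_i}a_i\,\beta\big(R^i(t-\tau_z)\big).
\]
We call the terms with a given $i$ the bumps of level $i$. The intervals $[\tau_z,\tau_z+R^{-i}/2]$ are disjoint for different words of length $i$. Those of the two extensions of $z$ lie in $[\tau_z,\tau_z+\frac32R^{-i-1}]$. It follows that the bumps have disjoint supports in $[1,2]$ and that $\psi_k(\tau_y)=0$ for $y\in X_0$. It also follows that a bump of level $j$ lying to the right of $\tau_y$ is at distance at least $R^{-j-1}/2$ from it.

Over a distance $\sigma$, a bump of level $i$ varies by at most $a_i\min(1,R^{i+1}\sigma)$, which is at most $R\,\omega(\sigma)$ by concavity. Two points meet at most two bumps, and so
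\begin{equation}\label{modulus}
\omega_{\psi_k}\leq4R\,\omega .
\end{equation}

Take $\psi=\psi_k$ in Lemma \ref{delay}. We claim that
\begin{equation}\label{coefficient}
\big|(-1)^{y_i}m_{\tau_y}(\xi_i)-a_i\big|\leq a_i/2\qquad(y\in X_0,\ 1\leq i\leq k).
\end{equation}
Indeed,
\[
m_{\tau_y}(\xi_i)=\int_0^\infty\psi_k(\tau_y+\theta/\xi_i)\,e^{-\theta}\,d\theta .
\]
For $0.03\leq\theta\leq30$ the factor $\psi_k(\tau_y+\theta/\xi_i)$ equals $(-1)^{y_i}a_i$. For other $\theta$ its modulus is at most $a_i$, unless its argument falls in a bump of level $j<i$. In that case $\theta\geq R^{i-j-1/2}/2\geq50$, and $a_j\leq R^{i-j}a_i\leq200\,\theta a_i$. The left-hand side of \eqref{coefficient} is thus at most
\[
a_i\Big(2\big(0.03+e^{-30}\big)+200\int_{50}^\infty\theta e^{-\theta}\,d\theta\Big)\leq a_i/2 .
\]

By \eqref{haar},
\[
W(x)=\sum_{i=1}^k(-1)^{x_i}c_i(x_{<i}),
\]
where $c_i(x_{<i})$ is the average of $(-1)^{y_i}m_{\tau_y}(\xi_i)$ over the points with $y_{<i}=x_{<i}$. This is a martingale, and $a_i/2\leq c_i\leq3a_i/2$ by \eqref{coefficient}. With $b_k^2=\sum_{i\leq k}a_i^2$, orthogonality gives $\|W\|_2\geq b_k/2$, and Burkholder's inequality gives $\|W\|_4\leq Cb_k$. The Paley--Zygmund inequality then yields $\|W\|_{1,\infty}\geq cb_k$. By Lemma \ref{delay} there is a chain $A_k$ on which the multiplier $m^{(k)}$ of $\psi_k$ has weak type norm at least $cb_k/2$. Note that $b_k\to\infty$.

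It remains to assemble a single example. Normalize the $k$-th chain to have mass $2^{-k}$, and let
\[
A=\bigoplus_kA_k/L_k,\qquad \psi(t)=\sum_k\psi_k(t/L_k),\qquad L_{k+1}>2L_k .
\]
The bumps remain disjoint, so $\psi$ is bounded and satisfies \eqref{modulus}. On the $k$-th chain, $m(A)=\sum_jm^{(j)}(L_jA_k/L_k)$. Each $A_k$ has finite spectrum, and $|m^{(j)}(\xi)|\leq a_1(e^{-\xi}-e^{-2\xi})$. We can therefore choose the $L_k$ inductively so large that, whenever $j\neq k$, the $j$-th term has norm at most $2^{-j}$ on $L^1$ of the $k$-th chain. Then $m(A)$ is not of weak type $(1,1)$, and $\psi/(4R)$ has the properties required in (a). \qed

\section{Acknowledgments}

Several ingredients are borrowed. The comparison between $\phi(T_tf)$ and $T_t(\phi(f))$ comes from \cite{CM}, and the use of an obstacle problem for weak type estimates from \cite{OSS}. The evolution in Lemma \ref{decomposition} is a one-phase Stefan problem, and a continuous-time form of the filling scheme of Chacon and Ornstein \cite{ChO} (see also \cite{Ro}). The truncation in Section 4 is a relative of Gundy's martingale decomposition \cite{G}. The lifting to a Markov operator in Lemma \ref{reduction} is a known device (cf.\ \cite{H}). Delayed mass and hierarchical mixing appear in the counterexamples of \cite{O,Tao}. We understand that Spector and Stockdale have recently obtained a weak type bound of order $\log n$ for the heat maximal function on $\mathbb{R}^n$. That result is close in nature to Theorem \ref{two}, and we claim no priority in the Euclidean case.

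\end{document}
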